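\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,mathrsfs,amssymb}
\usepackage{times}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\co}{{\mathcal O}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\se}{{\mathscr E}}
\newcommand{\sh}{{\mathscr H}}
\newcommand{\si}{{\mathscr I}}
\newcommand{\sr}{{\mathscr R}}
\newcommand{\fH}{{\mathfrak H}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\red}{\hfill $\diamond$}
\newcommand{\di}{\partial}
\newcommand{\dbar}{\bar \partial}
\newcommand{\ii}{\sqrt{-1}}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{d-thm}[lem]{\sc Theorem}
\newtheorem{prop}[lem]{\sc Proposition}
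\theoremstyle{definition}
\newtheorem{defn}[lem]{\sc Definition}
\newtheorem{rmk}[lem]{\sc Remark}

\title{Bargmann-Fock Extension From Uniformly Reduced Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the hypersurfaces $W\subset\C^n$, other than sets of uniqueness, from which every weighted-$L^2$ holomorphic function extends to an element of a generalized Bargmann-Fock space. Extension holds if and only if $W$ has upper density less than $1$ and every limit of translates of $W$ is a reduced divisor. Nothing is assumed about the singularities or the area of $W$. Sets of uniqueness are a true exception: for $n\ge 2$, extension holds from certain smooth hypersurfaces of arbitrarily large density. We also show that our conditions remain sufficient without a positive lower bound on the curvature of the weight, but not without the upper bound, and we determine all algebraic hypersurfaces with the extension property. These results settle several questions of Pingali and Varolin.
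\end{abstract}

\maketitle

\section*{Introduction}

A discrete subset of $\C$ is interpolating for a generalized Bargmann-Fock space exactly when it is uniformly separated and has upper density less than $1$ \cite{seip,sw,bo,os}. The purpose of this article is to find the corresponding theorem for hypersurfaces in $\C^n$.

Ortega-Cerd\`a, Schuster and Varolin \cite{osv} showed that a smooth hypersurface is interpolating if it is \emph{uniformly flat} and has density less than $1$. Pingali and Varolin \cite{pv} extended this result to hypersurfaces whose singularities are uniformly transverse crossings of smooth sheets. They asked for the condition that should replace uniform flatness. The necessity of the density condition has also been open \cite{p}. Even for algebraic hypersurfaces, what is known beyond the uniformly flat case seems to consist of examples \cite{pv,pv2,mpv}; see \cite{wz} for a recent account.

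We need some notation. Let $\omega=\frac{\ii}{2}\di\dbar|z|^2$, and let $\vp:\C^n\to\R$ be a $\sC^2$ function such that
\begin{equation}\label{bf}
\ve\omega\le\ii\di\dbar\vp\le M\omega
\end{equation}
for some $\ve,M>0$. Let $W\subset\C^n$ be a closed analytic hypersurface, and let $\sigma$ be the area measure of its regular part. As in \cite{pv}, $\co(W)$ consists of the functions that are locally restrictions of ambient holomorphic functions, or equivalently restrictions of entire functions. We set
\begin{align*}
\sh(\C^n,\vp)&:=\Big\{F\in\co(\C^n)\ ;\ \|F\|^2:=\int_{\C^n}|F|^2e^{-\vp}dV<+\infty\Big\},\\
\fH(W,\vp)&:=\Big\{f\in\co(W)\ ;\ \|f\|_W^2:=\int_W|f|^2e^{-\vp}d\sigma<+\infty\Big\},\\
\si=\si(W,\vp)&:=\{F\in\sh(\C^n,\vp)\ ;\ F|_W=0\}.
\end{align*}
We call the restriction map $\sr_W$ \emph{surjective} if each element of $\fH(W,\vp)$ extends to an element of $\sh(\C^n,\vp)$, and \emph{injective} if $\si=0$, i.e., if $W$ is a set of uniqueness. We do not assume that $\sr_W$ is bounded.

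We call $W$ \emph{uniformly reduced} if its area in unit balls is bounded and no weak limit of translates of $W$ has a multiple component. This notion is discussed in Section \ref{red-section}, and the upper density $D^+_\vp(W)$ is recalled in Section \ref{density-section}. Our main result is the following.

\begin{thm}\label{main}
Let $\vp$ satisfy \eqref{bf} and let $W\subset\C^n$ be any hypersurface. The following are equivalent.
\begin{enumerate}
\item[(a)] $\sr_W$ is surjective and not injective.
\item[(b)] $\sr_W$ is not injective, and there is a constant $A>0$ such that
\begin{equation}\label{cr}
\dist(G,\si)\le A\|G\|_W\quad\text{for all }G\in\sh(\C^n,\vp).
\end{equation}
\item[(c)] $W$ is uniformly reduced and $D^+_\vp(W)<1$.
\end{enumerate}
Moreover, if $\sr_W$ is both surjective and injective then $D^+_\vp(W)>1$.
\end{thm}

The implication (c)$\Rightarrow$(a) extends \cite[Theorem 1]{pv} to singularities of every type. The converse shows that neither hypothesis can be weakened. In particular, among hypersurfaces of density at most $1$, condition (c) is equivalent to the surjectivity of $\sr_W$.

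When $n=1$ the map $\sr_W$ is never bijective, and Theorem \ref{main} is the classical theorem (Remark \ref{n=1}). One would like to delete the words ``and not injective'' in every dimension. Our second result shows that this is impossible, and gives a negative answer to Open Problem 4.10 of \cite{pv}. The form $\Upsilon^W_r$ in the statement is defined in Section \ref{density-section}.

\begin{thm}\label{dense}
Let $n\ge2$, let $\vp$ satisfy \eqref{bf}, and let $W$ be uniformly reduced. If $\Upsilon^W_r\ge(1+\delta)\ii\di\dbar\vp_r$ for some $r,\delta>0$, then $\sr_W:\sh(\C^n,\vp)\to\fH(W,\vp)$ is an isomorphism. There are smooth, uniformly flat hypersurfaces of this kind with arbitrarily large density.
\end{thm}

We do not characterize the hypersurfaces for which $\sr_W$ is bijective. Proposition \ref{product} shows that doing so would require a description of all sets of uniqueness for the Fock space in one variable.

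It was conjectured in \cite[Conjecture 4.13]{pv} that, for sufficiency, \eqref{bf} can be replaced by plurisubharmonicity. Pingali \cite{p} removed the lower bound in \eqref{bf} for finite unions of uniformly transverse, uniformly flat smooth hypersurfaces. We show that the lower bound can always be removed, and that the conjecture itself is false.

\begin{thm}\label{psh}
\begin{enumerate}
\item[(i)] Let $\vp$ be a $\sC^2$ function with $0\le\ii\di\dbar\vp\le M\omega$, and let $W$ be uniformly reduced. If $\ii\di\dbar\vp_r\ge(1+\delta)\Upsilon^W_r$ for some $r,\delta>0$, then $\sr_W$ is surjective.
\item[(ii)] There are a smooth weight $\vp$ on $\C^2$ with $\ii\di\dbar\vp\ge\omega$ and a uniformly flat singular curve $W$ with $D^+_\vp(W)=0$ such that $\sr_W$ is not surjective.
\end{enumerate}
\end{thm}

Finally, we answer the Basic Question of \cite{pv2}.

\begin{thm}\label{alg}
Let $\vp$ satisfy \eqref{bf}, let $P$ be a square-free polynomial on $\C^n$, and let $W=\{P=0\}$. Then $\sr_W$ is surjective if and only if every nonzero limit of polynomials $c_jP(\cdot+a_j)$, with $c_j\in\C$ and $a_j\in\C^n$, is square-free. For smooth $W$, this condition is equivalent to uniform flatness when $n=2$, and is strictly weaker when $n\ge3$.
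\end{thm}

Thus the conjecture that uniform flatness is necessary for smooth algebraic hypersurfaces (see \cite[\S1]{wz}) holds for plane curves and fails in higher dimensions.

The proof of sufficiency follows the plan of \cite{osv,pv}: we extend locally and patch with H\"ormander's Theorem. The local step uses the classical combination of Weierstrass division and the discriminant, made uniform by compactness. Weak limits of translates go back to Beurling, and were used for Fock spaces in \cite{seip,os,ghor}. The principal new argument is the one for the necessity of the density condition. We show that \eqref{cr} allows one to localize functions vanishing on $W$, and then use a maximum principle to produce, from a single nonzero element of $\si$, elements of $\si$ concentrated near every point of $\C^n$.

\section{Mean-value inequalities and $L^2$ estimates}

Unless stated otherwise, $\vp$ is $\sC^2$ and $0\le\ii\di\dbar\vp\le M\omega$. We write
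\[
|F|^2_\vp:=|F|^2e^{-\vp},\quad z\cdot\bar a:=\sum z_j\bar a_j,\quad\langle z\rangle:=(1+|z|^2)^{1/2},\quad Lu(\xi):=\sum\frac{\di^2u}{\di z_j\di\bar z_k}\xi_j\bar\xi_k.
\]
We fix an entire function $T$ that generates the ideal of $W$. By the Poincar\'e-Lelong formula,
\begin{equation}\label{pl}
m_\xi:=L(\log|T|^2)(\xi)=\pi\frac{|\di_\xi T|^2}{|\di T|^2}\,\sigma,
\end{equation}
where $\di_\xi=\sum\xi_j\di/\di z_j$ and $|\di T|^2=\sum|\di T/\di z_j|^2$. We say that $W$ has \emph{bounded area} if $\sup_z\sigma(B(z,1))<+\infty$.

A \emph{kernel} is a bounded, radial, compactly supported probability density on $\C^n$. An example is $\beta_r:=\mathbf 1_{B(0,r)}/\vol(B(0,r))$. The mean of $\vp$ over a sphere of radius $s$ exceeds the value at the center by a number in $[0,Cs^2]$. Hence $\vp*\theta-\vp$ is bounded for each kernel $\theta$, and replacing $\vp$ by $\vp*\theta$ replaces our norms by equivalent ones. For the same reason, if $F$ is holomorphic in $B(z,s)$ then
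\begin{equation}\label{logmean}
\log|F(z)|^2_\vp\le(\log|F|^2_\vp)*\beta_s(z)+Cs^2,
\end{equation}
and therefore
\begin{equation}\label{mean}
|F(z)|_\vp^2\le C_s\int_{B(z,s)}|F|^2_\vp\,dV.
\end{equation}
In particular, $\sr_W$ is bounded when $W$ has bounded area.

\begin{lem}\label{jensen}
If $u\in\co(\C^n)$ vanishes on $W$, $u(w)\ne0$ and $s\ge1$, then
\[
\sigma(B(w,s))\le Cs^{2n-2}\Big(s^2+\sup_{B(w,2s)}\log|u|_\vp^2-\log|u(w)|^2_\vp\Big),
\]
where $C$ depends only on $n$ and $M$.
\end{lem}

\begin{proof}
By Jensen's formula, the mean of $\log|u|^2$ over $\di B(w,2s)$ exceeds $\log|u(w)|^2$ by at least $c_n\int_s^{2s}\sigma(B(w,t))t^{1-2n}dt$. The corresponding excess for $\vp$ is at most $Cs^2$.
\end{proof}

\begin{lem}\label{spread}
Let $\theta$ be a kernel supported in $B(0,1)$, and let $c_0,R>0$. There is a constant $C$ such that if $F\in\sh(\C^n,\vp)$, $\|F\|\le1$, $|F(q)|_\vp\ge c_0$ and $|a-q|\le R$, then $(\log|F|^2_\vp)*\theta(a)\ge-C$. In particular, $|F|_\vp^2\ge e^{-C}$ at some point of $B(a,1)$.
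\end{lem}

\begin{proof}
By \eqref{mean}, $h:=\log|F|_\vp^2-C'\le0$ for a suitable constant $C'$. Since $\theta(a-\cdot)\le C''\beta_{R+1}(q-\cdot)$, we have $h*\theta(a)\ge C''h*\beta_{R+1}(q)$. The right side is bounded below by \eqref{logmean}.
\end{proof}

To a smooth kernel $\theta$ we associate the smooth functions
\begin{equation}\label{psi}
\lambda:=(\log|T|^2)*\theta\quad\text{and}\quad\psi:=\vp*\theta-\lambda.
\end{equation}
By the sub-mean value property,
\begin{equation}\label{mult}
|T|^2\le e^\lambda,\quad\text{and so}\quad|T|^2e^{-\vp}\le Ce^{-\psi}.
\end{equation}
The next lemma is a converse to \eqref{mult}.

\begin{lem}\label{divide}
Suppose $W$ has bounded area. If $h\in\co(B(z,s))$ vanishes on $W$, then
\[
|(h/T)(z)|^2e^{-\psi(z)}\le C\int_{B(z,s)}|h|_\vp^2\,dV,
\]
where $C$ depends only on $s$, $\theta$, $M$ and $W$.
\end{lem}

\begin{proof}
By Newton's theorem, $\beta_s-\theta=\Delta N$ for a bounded, compactly supported function $N$. Thus $(\vp-\log|T|^2)*\beta_s-\psi=\Delta(\vp-\log|T|^2)*N$ is bounded. It follows that
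\[
\log|(h/T)(z)|^2\le(\log|h/T|^2)*\beta_s(z)\le(\log|h|_\vp^2)*\beta_s(z)+\psi(z)+C.
\]
We conclude by the concavity of the logarithm.
\end{proof}

We shall use the following standard results of H\"ormander, Bombieri and Andreotti-Vesentini.

\begin{d-thm}\label{hor}
Let $\Phi:\C^n\to\R$ be $\sC^2$, and let $\gamma=\sum\gamma_jd\bar z_j$ be smooth and $\dbar$-closed.
\begin{enumerate}
\item[(i)] Suppose $\Phi$ is plurisubharmonic and $|\sum\gamma_j\bar\xi_j|^2\le h\,L\Phi(\xi)$ for all $\xi$, where $h\ge0$ and $he^{-\Phi}$ is integrable. Then $\dbar v=\gamma$ has a smooth solution with $\int|v|^2e^{-\Phi}dV\le\int he^{-\Phi}dV$. In particular, if $\ii\di\dbar\Phi\ge\delta\omega$ with $\delta>0$, one can achieve
\begin{equation}\label{solve}
\int|v|^2e^{-\Phi}dV\le C_\delta\int|\gamma|^2e^{-\Phi}dV.
\end{equation}
\item[(ii)] If $\ii\di\dbar\Phi\ge\delta\omega$ and $p\in\C^n$, there exists $g\in\sh(\C^n,\Phi)$ with $g(p)=1$.
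\item[(iii)] If $n\ge2$, $\Phi$ is smooth and $\ii\di\dbar\Phi\le-\delta\omega$, then $\dbar v=\gamma$ again has a smooth solution satisfying \eqref{solve}.
\end{enumerate}
\end{d-thm}

For (i) and (iii) see \cite[Chapter VIII, \S\S4--6]{d}. In (iii) the Euclidean metric is complete, and if $t_1,\dots,t_n$ are the eigenvalues of $\ii\di\dbar\Phi$ then the curvature operator on $(0,1)$-forms has eigenvalues $-\sum_{j\ne k}t_j\ge(n-1)\delta$. Part (ii) follows from \cite[Theorem 4.4.4]{h} applied to $\Phi-\delta|z|^2/2$.

\section{Uniform reducedness}\label{red-section}

\begin{defn}
A \emph{limit} of $W$ is a weak limit of currents of integration $[W-a_j]$, where $a_j\in\C^n$. We say that $W$ is \emph{uniformly reduced} if it has bounded area and each of its limits is a reduced, possibly empty, divisor.
\red
\end{defn}

When $n=1$ this is uniform separation. The next lemma shows that if $W$ has bounded area then every sequence of translates has a convergent subsequence, and every limit is a divisor.

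\begin{lem}\label{compact}
Let $W$ have bounded area, let $\theta$ be a smooth kernel, and let $a_j\in\C^n$. After passing to a subsequence, there are entire functions $g_j$ and $h_j$ such that
\[
\vp_j:=(\vp*\theta)(\cdot+a_j)-2\re g_j,\quad\lambda_j:=\lambda(\cdot+a_j)-2\re h_j,\quad T_j:=e^{-h_j}T(\cdot+a_j)
\]
converge in $\sC^\infty(\C^n)$ to functions $\vp_\infty$, $\lambda_\infty$ and $T_\infty\not\equiv0$. Moreover $\lambda_\infty=(\log|T_\infty|^2)*\theta$, and $[W-a_j]$ converges to the divisor of $T_\infty$.
\end{lem}

\begin{proof}
The forms $\ii\di\dbar(\vp*\theta)$ and $\ii\di\dbar\lambda$ are bounded, as are their derivatives of each order. Their translates therefore converge in $\sC^\infty$ along a subsequence. Now $\ii\di\dbar$ is a continuous surjection from the Fr\'echet space $\sC^\infty(\C^n,\R)$ onto the Fr\'echet space of closed real $(1,1)$-forms. By the Open Mapping Theorem, a convergent sequence of such forms has a convergent sequence of potentials. Two potentials of one form differ by the real part of an entire function, and we obtain $g_j$ and $h_j$.

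Since $\theta$ is radial, $\log|T_j|^2\le(\log|T_j|^2)*\theta=\lambda_j$. Thus a subsequence of $T_j$ converges. The limit is not identically zero, since otherwise $\lambda_j\to-\infty$. Hence $\log|T_j|\to\log|T_\infty|$ in $L^1_{\rm loc}$, and the last assertions follow.
\end{proof}

Note that $F\mapsto e^{-g_j}F(\cdot+a_j)$ maps the spaces of $(W,\vp*\theta)$ isometrically onto those of $(W-a_j,\vp_j)$.

Uniform reducedness can also be expressed without limits. Let $\nu(w,t)$ be the ratio of $\sigma(B(w,t))$ to the area of a ball of radius $t$ in $\C^{n-1}$. By Lelong's theorem, $\nu(w,t)$ increases with $t$ and tends to the multiplicity at $w$ as $t\to0$.

\begin{prop}
A hypersurface $W$ of bounded area is uniformly reduced if and only if for each $s>0$ there exists $t>0$ such that every ball $B(z,s)$ with $z\in W$ contains a point $w\in W$ with $\nu(w,t)\le3/2$.
\end{prop}

\begin{proof}
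Suppose that $W$ is uniformly reduced, and that for some $s$ the condition fails with $t=1/j$ at $z_j\in W$. A subsequence of $W-z_j$ has a reduced limit, which contains $0$. This limit has a smooth point $w\in B(0,s)$, at which its area ratio is less than $3/2$ for some radius $t$. Take $w_j\in W$ with $w_j-z_j\to w$. Then $\nu(w_j,1/j)\le\nu(w_j,t)<3/2$ for large $j$, a contradiction.

Conversely, suppose the condition holds and a limit has a multiple component. Choose a small closed ball, centered on that component, that meets no other component. Passing to the limit in the condition, we find a point of the component in this ball at which the area ratio of the limit divisor is at most $3/2$ for some radius. But this ratio is at least $2$.
\end{proof}

Recall that a smooth hypersurface is \emph{uniformly flat} if it has a tubular neighborhood of constant radius.

\begin{prop}\label{flat}
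A smooth hypersurface is uniformly flat if and only if it has bounded area and all of its limits are reduced and smooth.
\end{prop}

\begin{proof}
By \cite[Proposition 3.2]{osv}, a uniformly flat hypersurface has bounded area, and in a neighborhood of fixed size of any of its points it is a single graph over the tangent space, with a uniform quadratic bound. This description passes to limits by Montel's Theorem.

For the converse, we claim that $\dist(w'-w,T_wW)\le C|w'-w|^2$ for all $w,w'\in W$. If the ratio of the two sides were unbounded along pairs $w_j,w_j'$, we could assume $w_j'-w_j\to0$. Apply Lemma \ref{compact} with $a_j=w_j$. Then $\di T_\infty(0)\ne0$, while Taylor's formula gives $|\di T_j(0)(w_j'-w_j)|\le C|w_j'-w_j|^2$, a contradiction. The claim is Federer's criterion for positive reach \cite[Theorem 4.18]{f}.
\end{proof}

\begin{rmk}
For singular $W$, uniform flatness is used in \cite[\S4.3]{pv} in the following form: in balls of a fixed radius, $W$ is a union of boundedly many graphs as above, which are pairwise uniformly transverse. Two such graphs cannot have the same limit, so $W$ is uniformly reduced. On the other hand, uniform reducedness imposes no condition on a compact part of $W$.
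\red
\end{rmk}

\section{Density}\label{density-section}

In this section $\vp$ satisfies \eqref{bf}.

\begin{defn}[\cite{osv,pv}]
Let $\vp_r:=\vp*\beta_r$ and $\Upsilon^W_r:=(\ii\di\dbar\log|T|^2)*\beta_r$. The \emph{upper density} of $W$ is
\[
D^+_\vp(W):=\limsup_{r\to\infty}\ \sup_{z\in\C^n,\ \xi\ne0}\frac{\Upsilon^W_r(z)(\xi,\bar\xi)}{\ii\di\dbar\vp_r(z)(\xi,\bar\xi)}=\limsup_{r\to\infty}\ \sup_{z\in\C^n,\ \xi\ne0}\frac{m_\xi(B(z,r))}{\int_{B(z,r)}L\vp(\xi)\,dV}.
\]
We normalize $\Upsilon_r^W$ as in \cite{pv2}, so that the critical density is $1$.
\red
\end{defn}

By \eqref{pl}, a hypersurface of finite density has bounded area.

\begin{lem}\label{small}
If $D^+_\vp(W)<1$, there is a smooth kernel $\theta$ for which $\ii\di\dbar\psi\ge\delta\omega$ with $\delta>0$. Moreover, $\si\ne0$.
\end{lem}

\begin{proof}
For some $r,\delta>0$ we have $\ii\di\dbar\vp_r-\Upsilon_r^W\ge\delta\omega$. Let $\theta$ be the convolution of $\beta_r$ with any smooth kernel. By Theorem \ref{hor}(ii) there is a nonzero $g\in\sh(\C^n,\psi)$, and $Tg\in\si$ by \eqref{mult}.
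\end{proof}

In the other direction, the density is less than $1$ as soon as $\si$ is large everywhere. For $c_0>0$ let
\[
\Sigma(c_0):=\{q\in\C^n\ ;\ |F(q)|_\vp\ge c_0\text{ for some }F\in\si\text{ with }\|F\|\le1\}.
\]

\begin{prop}\label{peak}
If $\sup_{p\in\C^n}\dist(p,\Sigma(c_0))<+\infty$ for some $c_0>0$, then $D^+_\vp(W)<1$.
\end{prop}

\begin{proof}
Fix a smooth kernel $\theta$ supported in $B(0,1)$. By Lemma \ref{spread}, for each $a\in\C^n$ there is $F_a\in\si$ with $\|F_a\|\le1$ such that $v_a:=(\log|F_a|^2_\vp)*\theta$ satisfies $v_a(a)\ge-C_0$, where $C_0$ is independent of $a$. Applying Lemma \ref{jensen} to $F_a$, with $s=2$, at a point of $B(a,1)$ where $|F_a|_\vp^2\ge e^{-C_0}$, we see that $W$ has bounded area.

We now glue the functions $\log|F_a/T|^2$ by taking maxima, in the manner of Richberg. By concavity,
\[
v_a(z)\le C_1+\log\int_{B(z,1)}|F_a|_\vp^2\,dV\le C_1.
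\]
Fix an integer $N\ge1$ with $C_1-\log N\le-C_0-2$. On one of the shells $4k\le|z-a|<4k+4$, $1\le k\le N$, the integral of $|F_a|^2_\vp$ is at most $1/N$. With $R_a:=4k+3$ for this $k$, we have
\begin{equation}\label{shell}
v_a(z)\le-C_0-2\quad\text{when }R_a-2\le|z-a|\le R_a.
\end{equation}
Let $\delta:=(4N+3)^{-2}$ and $\Psi:=\psi-\delta|z|^2$. The function
\[
U_a(z):=\Psi(z)+v_a(z)+\delta|z-a|^2=(\log|F_a/T|^2)*\theta(z)+\delta(|z-a|^2-|z|^2)
\]
is plurisubharmonic. Put $U(z):=\sup\{U_a(z)\ ;\ |z-a|<R_a\}$. Then
\[
\Psi-C_0\le U\le\Psi+C_1+1,
\]
the lower bound coming from $a=z$. By \eqref{shell}, the terms with $|z-a|\ge R_a-2$ are at most $\Psi(z)-C_0-1$ and do not affect the supremum. On any ball $B(z_0,1)$, therefore, $U$ is the supremum of the fixed family $\{U_a\ ;\ |z_0-a|<R_a-1\}$. Hence the upper semicontinuous regularization $U^*$ is plurisubharmonic, and
\[
\psi=\delta|z|^2+U^*+b\quad\text{with $b$ bounded}.
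\]

Let $|\xi|=1$. Since $b*\theta$ has bounded gradient, the divergence theorem gives $L(b*\theta)(\xi)*\beta_r=O(1/r)$. Thus the signed measure $\tau:=L\vp(\xi)dV-m_\xi$ satisfies
\[
\tau*\theta*\theta*\beta_r=L(\psi*\theta)(\xi)*\beta_r\ge\delta-C/r.
\]
The function $\beta_r-\theta*\theta*\beta_r$ is $O(r^{-2n})$ and is supported in $r-2\le|z|\le r+2$, while $|\tau|$ has bounded mass on unit balls. It follows that $\tau*\beta_r\ge\delta-C/r$ everywhere, uniformly in $\xi$. Since $L\vp(\xi)\le M$, we obtain $D_\vp^+(W)\le1-\delta/M$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section $\vp$ satisfies \eqref{bf}, except in Lemma \ref{open}.

\subsection{Local extensions}

\begin{lem}\label{local}
Let $T_j\to T_\infty\not\equiv0$ be a locally uniformly convergent sequence of entire functions. Assume that all the $T_j$, and $T_\infty$, have reduced divisors, and let $W_j=\{T_j=0\}$ have area measure $\sigma_j$. Then there exist $\rho\in(0,1)$ and $C>0$ with the following property. For all large $j$ and all $f\in\co(W_j)$ there is $\tilde f\in\co(B(0,\rho))$, depending linearly on $f$, such that $\tilde f=f$ on $W_j\cap B(0,\rho)$ and
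\[
\sup_{B(0,\rho)}|\tilde f|^2\le C\int_{W_j\cap B(0,1)}|f|^2d\sigma_j.
\]
\end{lem}

\begin{proof}
If $T_\infty(0)\ne0$, take $\rho$ small and $\tilde f=0$. If $T_\infty(0)=0$ and $n=1$, then $T_j$ has exactly one zero in a small disk, and we take $\tilde f$ constant.

In the remaining case choose unitary coordinates $(z',z_n)$ with $T_\infty(0,\cdot)\not\equiv0$. Choose a ball $B'$ and a disk $D$, centered at the origin, such that $B'\times D\Subset B(0,1)$ and $T_\infty$ has no zero on $\overline{B'}\times\di D$. For large $j\le\infty$, the function $T_j$ is, on $B'\times D$, a unit times a monic polynomial $P_j\in\co(B')[z_n]$ of fixed degree $d$ with all roots in $D$, and $P_j\to P_\infty$. Since the divisors are reduced, the discriminants $\Delta_j\in\co(B')$ of the $P_j$ are not identically zero.

Divide an entire extension of $f$ by $P_j$, and let
\[
\tilde f=\sum_{k<d}c_k(z')z_n^k,\qquad c_k\in\co(B'),
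\]
be the remainder. It agrees with $f$ on $W_j\cap(B'\times D)$. Where $\Delta_j\ne0$ it is the Lagrange interpolation polynomial of $f$, so it depends only on $f$, and does so linearly.

After a unitary change of $z'=(z'',z_{n-1})$ we have $\Delta_\infty(0,\cdot)\not\equiv0$. There is then a polydisk $Q''\times D'\Subset B'$, centered at the origin, such that $\Delta_\infty$ has no zero on $K:=\overline{Q''}\times\di D'$. Hence $|\Delta_j|\ge c>0$ on a fixed neighborhood $\Omega\Subset B'$ of $K$, for all large $j$. By Cramer's rule,
\[
\sum_k|c_k(z')|^2\le C\sum_{P_j(z',t)=0}|f(z',t)|^2,\qquad z'\in\Omega.
\]
Projection does not increase area, so the integral over $\Omega$ of the right side is at most $C\int_{W_j\cap B(0,1)}|f|^2d\sigma_j$. The sub-mean value property now bounds the $c_k$ on $K$, and the maximum principle in $z_{n-1}$ bounds them on $Q''\times D'$. Any $\rho$ with $B(0,\rho)\subset Q''\times D'\times D$ will do.
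\end{proof}

\begin{prop}\label{unif-local}
If $W$ is uniformly reduced, there exist $\rho\in(0,1)$ and $C>0$ such that for all $a\in\C^n$ and $f\in\co(W)$ there is $F_a\in\co(B(a,\rho))$ with $F_a=f$ on $W\cap B(a,\rho)$ and
\[
\sup_{B(a,\rho)}|F_a|_\vp^2\le C\int_{W\cap B(a,1)}|f|^2_\vp\,d\sigma.
\]
\end{prop}

\begin{proof}
Otherwise the assertion fails with $\rho=1/j$ and $C=j$ at some point $a_j$. Apply Lemma \ref{compact}. The divisor of $T_\infty$ is reduced, and the $\vp_j$ are uniformly bounded on $B(0,1)$. Lemma \ref{local}, applied to the functions $e^{-g_j}f(\cdot+a_j)$, gives a contradiction for large $j$.
\end{proof}

\begin{lem}\label{open}
Let $\vp$ be any continuous weight and $W$ any hypersurface. If $\sr_W$ is surjective, then the operator of minimal extension $\fH(W,\vp)\to\sh(\C^n,\vp)$ is bounded, and \eqref{cr} holds.
\end{lem}

\begin{proof}
Apply Lemma \ref{local}, near each point of $W$, to the constant sequence $T_j=T$. It shows that a Cauchy sequence in $\fH(W,\vp)$ has local extensions that converge uniformly. Thus $\fH(W,\vp)$ is complete. The space of entire $F$ with $\|F\|^2+\|F\|_W^2<+\infty$ is also complete, and restriction maps it boundedly onto $\fH(W,\vp)$. By the Open Mapping Theorem, each $f$ has an extension of norm at most $A\|f\|_W$. Taking $f=G|_W$ when $\|G\|_W<+\infty$, we obtain \eqref{cr}.
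\end{proof}

In particular, (a) implies (b).

\subsection{Patching}

\begin{prop}\label{patch}
Let $W$ be uniformly reduced. Suppose that, for some smooth kernel and some $\delta>0$, either $\ii\di\dbar\psi\ge\delta\omega$, or $n\ge2$ and $\ii\di\dbar\psi\le-\delta\omega$. Then $\sr_W$ is surjective.
\end{prop}

\begin{proof}
Let $f\in\fH(W,\vp)$, and let $\rho$ and $F_a$ be as in Proposition \ref{unif-local}. Let $a$ and $b$ range over a lattice so fine that the balls $B_a:=B(a,\rho/2)$ cover $\C^n$, and let $\{\chi_a\}$ be a subordinate partition of unity with uniformly bounded gradients. Put $N_a:=\int_{W\cap B(a,1)}|f|_\vp^2d\sigma$, so that $\sum N_a\le C\|f\|_W^2$. By Lemma \ref{divide} with $s=\rho/2$, the holomorphic functions $g_{ab}:=(F_a-F_b)/T$ satisfy
\[
|g_{ab}|^2e^{-\psi}\le C(N_a+N_b)\quad\text{on }B_a\cap B_b.
\]
The smooth function $\tilde F:=\sum\chi_aF_a$ has $\|\tilde F\|\le C\|f\|_W$, and on $B_b$ it equals $F_b+T\sum_a\chi_ag_{ab}$. Hence $\tilde F|_W=f$ and $\dbar\tilde F=T\gamma$, where $\gamma$ is the smooth closed form given on $B_b$ by $\sum_ag_{ab}\dbar\chi_a$. We have $\int|\gamma|^2e^{-\psi}dV\le C\|f\|_W^2$. By Theorem \ref{hor} there is a smooth $v$ with $\dbar v=\gamma$ and $\int|v|^2e^{-\psi}dV\le C\|f\|_W^2$. Then $\tilde F-Tv$ is an entire extension of $f$, and it has finite norm by \eqref{mult}.
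\end{proof}

Proposition \ref{patch} and Lemma \ref{small} show that (c) implies (a).

\subsection{Localizing functions that vanish on $W$}

We turn to (b)$\Rightarrow$(c). At this stage $W$ is not known to have bounded area. The remedy is that the area can be large only where functions vanishing on $W$ are small.

\begin{lem}\label{localize}
Assume \eqref{cr}. There exist $\eta,R_0,c_0>0$, depending only on $n$, $\ve$, $M$ and $A$, with the following property. If $u\in\co(\C^n)$ vanishes on $W$ and, for some $p\in\C^n$,
\[
|u(p)|_\vp=1\quad\text{and}\quad|u(z)|_\vp^2\le e^{\eta|z-p|^2}\ \text{ for all }z\in\C^n,
\]
then $B(p,R_0)$ meets $\Sigma(c_0)$.
\end{lem}

\begin{proof}
We may take $p=0$. We write $B_R=B(0,R)$ and $E(R):=\int_{B_R}|u|_\vp^2dV$. The number $\eta\le1$ will be chosen last, and the constants below do not depend on it. By \eqref{mean} and the hypothesis,
\begin{equation}\label{Ebounds}
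c_1\le E(R)\le C_1R^{2n}\quad\text{if }R\ge1\text{ and }\eta R^2\le1.
\end{equation}

\smallskip\noindent\emph{Step 1: a weight that dominates the area.} Lemma \ref{jensen} gives
\[
\sigma(B(w,s))\le Cs^{2n}\big(1+\eta|w|^2+\log^+(1/|u(w)|^2_\vp)\big),\qquad s\ge1.
\]
For $0<\kappa\le1$ the function
\[
\mu(w):=1+\int_We^{-\kappa\langle w-\zeta\rangle}d\sigma(\zeta)
\]
is therefore finite and smooth, and $\ii\di\dbar\log\mu\le\mu^{-1}\ii\di\dbar\mu\le C_n\kappa\,\omega$. Fix $\kappa$ with $C_n\kappa\le\ve/2$. Then $\ii\di\dbar(\vp-\log\mu)\ge\frac\ve2\omega$, and
\begin{equation}\label{mu}
\sigma(B(w,1))\le C\mu(w),\qquad\mu(w)\le C\big(1+\eta|w|^2+\log^+(1/|u(w)|^2_\vp)\big).
\end{equation}

Let $R\ge2$ and $\eta R^2\le1$. For $x>0$ and $0<y\le1$ one has $x\log^+(1/x)\le x\log(1/y)+y$. Taking $x=|u|_\vp^2$ and $y=R^{-2n}$, and using $E(3R)\ge c_1$, we get
\begin{equation}\label{entropy}
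\int_{B_{3R}}|u|_\vp^2\,\mu\,dV\le CE(3R)\log R.
\end{equation}

\smallskip\noindent\emph{Step 2: cutting off.} Let $\chi:\C^n\to[0,1]$ be smooth, supported in $B_{2R}$ and equal to $1$ on $B_R$, with $|d\chi|\le2/R$. By Theorem \ref{hor}(i) for the weight $\vp-\log\mu$, and by \eqref{entropy}, there is $v$ with $\dbar v=u\dbar\chi$ and
\[
\int|v|^2_\vp\,\mu\,dV\le CR^{-2}E(3R)\log R.
\]
Then $G:=\chi u-v\in\sh(\C^n,\vp)$. For $\zeta\in W$, the entire function $G-\chi(\zeta)u=(\chi-\chi(\zeta))u-v$ takes the value $G(\zeta)$ at $\zeta$. Thus \eqref{mean} gives
\[
|G(\zeta)|^2_\vp\le C\int_{B(\zeta,1)}\big(|v|_\vp^2+R^{-2}\mathbf 1_{B_{3R}}|u|^2_\vp\big)dV.
\]
Integrating over $W$, and using Fubini's Theorem, \eqref{mu} and \eqref{entropy}, we find that $\|G\|_W^2\le CR^{-2}E(3R)\log R$. By \eqref{cr}, the orthogonal projection $F$ of $G$ onto $\si$ satisfies
\begin{equation}\label{approx}
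\|\chi u-F\|^2\le C_2R^{-2}E(3R)\log R.
\end{equation}

\smallskip\noindent\emph{Step 3: choice of scale.} Let $Q:=3^{2n+1}$. Fix $R_1\ge2$ such that $C_2QR^{-2}\log R\le1/4$ for all $R\ge R_1$, and then fix $k\ge1$ with $c_1Q^k>C_1(3^kR_1)^{2n}$. Set $R_0:=3^kR_1$ and $\eta:=R_0^{-2}$. By \eqref{Ebounds}, one of the radii $R=3^jR_1$, $0\le j<k$, satisfies $E(3R)\le QE(R)$. For this radius \eqref{approx} gives $\|\chi u-F\|^2\le E(R)/4$. Consequently
\[
\int_{B_R}|F|_\vp^2dV\ge\tfrac14E(R)\quad\text{and}\quad\|F\|^2\le4QE(R).
\]
Hence $F\ne0$, and $|F|^2_\vp\ge\|F\|^2/(16Q\vol(B_{R_0}))$ at some point of $B_{R_0}$.
\end{proof}

\subsection{Necessity of the density condition}

\begin{prop}\label{nec-density}
Assume \eqref{cr}. If $\si\ne0$, or if $D^+_\vp(W)\le1$, then $D_\vp^+(W)<1$.
\end{prop}

\begin{proof}
Let $\eta$, $R_0$ and $\Sigma=\Sigma(c_0)$ be as in Lemma \ref{localize}. We begin with an observation.
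\begin{enumerate}
\item[$(*)$] If $u\not\equiv0$ is entire and vanishes on $W$, and $|u(z)|_\vp^2e^{-\eta|z-p|^2}$ attains its maximum at $z^*$, then $\dist(z^*,\Sigma)<R_0$.
\end{enumerate}
Indeed, $|z-p|^2-|z-z^*|^2=2\re l(z)$ for a holomorphic affine function $l$, and a constant multiple of $ue^{-\eta l}$ satisfies the hypotheses of Lemma \ref{localize} at the point $z^*$.

Next we show that $\Sigma\ne\emptyset$. Let $\vp':=\vp+\eta|z|^2/2$. There is a nonzero $u\in\si(W,\vp')$. This is clear if $\si\ne0$. If $D_\vp^+(W)\le1$, then $D^+_{\vp'}(W)<1$ by the upper bound in \eqref{bf}, and Lemma \ref{small} applies. By \eqref{mean} for $\vp'$, the function $|u|_\vp^2e^{-\eta|z|^2}$ tends to $0$ at infinity. It therefore has a maximum, and $(*)$ applies.

By Proposition \ref{peak}, it remains to bound $D:=\dist(p,\Sigma)$ independently of $p$. Assume $D>R_0+2$. Choose $q\in\Sigma$ with $|q-p|\le D+1$, and $F\in\si$ with $\|F\|\le1$ and $|F(q)|_\vp\ge c_0$. Let $a$ be the point of the segment $[p,q]$ with $|a-p|=D-R_0-2$. Then $|a-q|\le R_0+3$, so Lemma \ref{spread} provides a point $w$ with
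\[
|w-p|\le D-R_0-1\quad\text{and}\quad|F(w)|_\vp^2\ge c,
\]
where $c>0$ is independent of $p$. Since $|F|_\vp^2\le C$, the function $|F(z)|^2_\vp e^{-\eta|z-p|^2}$ has a maximum point $z^*$, and $|z^*-p|\ge D-R_0$ by $(*)$. Comparing the values at $w$ and $z^*$ gives
\[
c\,e^{-\eta(D-R_0-1)^2}\le Ce^{-\eta(D-R_0)^2}.
\]
Thus $\eta(2D-2R_0-1)\le\log(C/c)$, and $D$ is bounded.
\end{proof}

Together with Lemmas \ref{open} and \ref{small}, Proposition \ref{nec-density} also proves the last assertion of Theorem \ref{main}.

\subsection{Necessity of uniform reducedness}

Assume (b). We now know that $D^+_\vp(W)<1$, so $W$ has bounded area. Let $\theta$ be as in Lemma \ref{small}. Suppose that the translates $W_j:=W-a_j$ converge to a divisor with a multiple irreducible component $Z$. We use the notation of Lemma \ref{compact}, and write $\|\cdot\|_j$ and $\|\cdot\|_{W_j}$ for the norms defined by $\vp_j$. The estimate \eqref{cr} holds for $(W_j,\vp_j)$ with a constant independent of $j$.

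Write $T_\infty=ST'$, where $S$ generates the ideal of $Z$. Since $Z$ is multiple, $T'$ vanishes wherever $T_\infty$ does. The smooth weight
\[
\Phi:=\vp_\infty-(\log|T'|^2)*\theta=(\vp_\infty-\lambda_\infty)+(\log|S|^2)*\theta
\]
satisfies $\ii\di\dbar\Phi\ge\delta\omega$. By Theorem \ref{hor}(ii) there is $g\in\sh(\C^n,\Phi)$ that does not vanish identically on $Z$. As in \eqref{mult}, $G:=gT'\in\sh(\C^n,\vp_\infty)$. The function $G$ vanishes on $\{T_\infty=0\}$ but is not divisible by $T_\infty$.

Let $R>2$, let $\chi$ be the cut-off function used in Lemma \ref{localize}, and put $e(R):=\int_{|z|>R-2}|G|^2e^{-\vp_\infty}dV$. By Theorem \ref{hor}(i) there are solutions of $\dbar v_j=G\dbar\chi$ with $\limsup_j\|v_j\|_j^2\le Ce(R)$. We claim that the entire functions $G_j:=\chi G-v_j$ satisfy
\[
\limsup_{j\to\infty}\|G_j\|^2_{W_j}\le Ce(R),
\]
with $C$ independent of $R$. By \eqref{mean} and the area bound, the part of $W_j$ outside $B(0,R-1)$ contributes at most $C\int_{|z|>R-2}|G_j|^2e^{-\vp_j}dV$, whose upper limit is at most $Ce(R)$. In $B(0,R)$ we have $G_j=G-v_j$ with $v_j$ holomorphic, so the contribution of $v_j$ on $W_j\cap B(0,R-1)$ is at most $C\|v_j\|_j^2$. Finally, the supremum of $|G|$ on $W_j\cap B(0,R)$ tends to $0$, because $G$ vanishes on $\{T_\infty=0\}$. This proves the claim.

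By \eqref{cr} there are entire functions $F_j$, divisible by $T_j$, with $\limsup_j\|F_j-\chi G\|_j^2\le Ce(R)$. Since $e(R)\to0$ as $R\to\infty$, a diagonal choice yields a subsequence of indices $j$ and entire functions $F_j$, divisible by $T_j$, that converge locally uniformly to $G$. The inequality of currents $\ii\di\dbar\log|F_j|^2\ge\ii\di\dbar\log|T_j|^2$ passes to the limit. Hence $T_\infty$ divides $G$, a contradiction. This completes the proof of Theorem \ref{main}.\qed

\begin{rmk}\label{n=1}
Let $n=1$, and suppose $\sr_W$ is surjective and $W\ne\emptyset$. If one point is removed from $W$, the restriction map remains surjective and is not injective. The density is unchanged, so $D_\vp^+(W)<1$, and $\sr_W$ is not injective by Lemma \ref{small}. Thus Theorem \ref{main} contains the one-dimensional interpolation theorem.
\red
\end{rmk}

\section{Dense hypersurfaces may have extension}

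\subsection{Proof of Theorem \ref{dense}}

The argument is an $L^2$ analogue of the extension of sections from a sufficiently ample divisor in a projective manifold.

Let $\theta$ be the convolution of $\beta_r$ with a smooth kernel. Then $\ii\di\dbar\psi\le-\delta\ve\omega$, so $\sr_W$ is surjective by Proposition \ref{patch}. It is bounded because $W$ has bounded area. If $F\in\si$, then $|F/T|^2e^{-\psi}$ is integrable by Lemma \ref{divide}. This function is plurisubharmonic, because $-\psi$ is, so it vanishes identically. Thus $\sr_W$ is an isomorphism.

For the examples, let $W_1\subset\C^n$ be the preimage of a smooth ample divisor in an abelian variety $\C^n/\Lambda$. All limits of $W_1$ are translates of $W_1$, so $W_1$ is uniformly flat by Proposition \ref{flat}. By periodicity, $\Upsilon_r^{W_1}$ converges uniformly, as $r\to\infty$, to the constant form $\Theta$ cohomologous to $2\pi$ times the divisor. This form is positive definite because the divisor is ample. For the dilate $W=tW_1$ the corresponding form is $t^{-2}\Theta$. Hence $W$ satisfies our hypothesis for all small $t>0$, and $D^+_\vp(W)\to\infty$ as $t\to0$.\qed

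\begin{rmk}
Open Problem 4.10 of \cite{pv} asks whether surjectivity implies $D^+_\vp(W)<1$ when the measure $\sigma$ is divided by a constant multiple of $|\di T|^2\exp(-(\log|T|^2)*\beta_r)$. In our examples this function on $W$ is continuous, positive and periodic. The resulting space is therefore $\fH(W,\vp)$, and the answer is negative.
\red
\end{rmk}

\subsection{The bijective case is not governed by density}

\begin{prop}\label{product}
Let $\Lambda=\Z+\ii\Z$, let $\Gamma\subset\C$ be closed and discrete, and let $W=(\Lambda\times\C)\cup(\C\times\Gamma)$. For the weight $|z|^2$ on $\C^2$, the map $\sr_W$ is injective. It is surjective if and only if $\Gamma$ is a set of uniqueness for $\mathscr F:=\sh(\C,|\cdot|^2)$.
\end{prop}

\begin{proof}
The sets $\Lambda$ and $\Lambda-\{0\}$ are uniformly separated and have lower density $\pi>1$. By \cite{sw}, restriction of $\mathscr F$ to either set is an isomorphism onto a closed subspace. In particular $\sr_W$ is injective. Let $V\subset\fH(\Lambda,|\cdot|^2)$ be the image of $\mathscr F$.

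Suppose $\Gamma$ is a set of uniqueness, and let $f\in\fH(W,|\cdot|^2)$. Then $y\mapsto f(\cdot,y)|_\Lambda$ is a Fock function with values in $\fH(\Lambda,|\cdot|^2)$. Its projection to $V^\perp$ vanishes on $\Gamma$, hence identically. Applying the isomorphism $V\to\mathscr F$, we obtain $F\in\sh(\C^2,|\cdot|^2)$ equal to $f$ on $\Lambda\times\C$. For $y\in\Gamma$, the function $F(\cdot,y)-f(\cdot,y)\in\mathscr F$ vanishes on $\Lambda$. Thus $F$ extends $f$.

Conversely, suppose a nonzero $g\in\mathscr F$ vanishes on $\Gamma$. Let $f(0,y)=g(y)$, and let $f=0$ on the other lines of $W$. Then $f\in\fH(W,|\cdot|^2)$. An extension of finite norm would vanish on $(\Lambda-\{0\})\times\C$, and hence everywhere, which is impossible.
\end{proof}

For example, $\sqrt\pi\Lambda$ with one point removed is a set of uniqueness, and with two points removed it is not \cite{per}. The two resulting curves are uniformly reduced and have the same density, and only the first has the extension property.

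\section{Plurisubharmonic weights}

\subsection{Proof of Theorem \ref{psh}(i)}

The patching of Proposition \ref{patch} produces errors in all directions, including those in which $\vp$ has no curvature. We construct instead a smooth extension whose error in each direction is controlled by the curvature in that direction.

Let $\theta$ be the convolution of $\beta_r$ with a smooth kernel. By Proposition \ref{patch}, $\sr_W$ is surjective for the weight $\vp+|z|^2$. We now replace $\vp$ by $\vp*\theta$, so that $\psi=\vp-\lambda$. The hypothesis gives $L\vp\ge(1+\delta)L\lambda$, and hence
\begin{equation}\label{compare}
0\le L\lambda\le L\vp\le(1+\delta^{-1})L\psi.
\end{equation}
For $a\in\C^n$ put $\vp_a:=\vp+|z-a|^2$, $\psi_a:=\psi+|z-a|^2$ and $\si_a:=\si(W,\vp_a)$. Let $(\cdot,\cdot)_a$ and $\|\cdot\|_a$ be the inner product and norm of $L^2(e^{-\vp_a})$. Inequalities \eqref{mean} and \eqref{mult} and Lemma \ref{divide} hold for $(\vp_a,\psi_a)$ uniformly in $a$. All constants below are independent of $a$.

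\smallskip\noindent\emph{Step 1: a smooth extension.} Let $\se_0$ be the operator of minimal extension for $\vp_0$, which is bounded by Lemma \ref{open}. Multiplication by $e^{z\cdot\bar a-|a|^2/2}$ maps the spaces of $\vp_a$ isometrically onto those of $\vp_0$. Thus the operator of minimal extension for $\vp_a$ is
\[
\se_af=e^{-z\cdot\bar a}\se_0(e^{z\cdot\bar a}f).
\]
It has the same norm as $\se_0$, and its range is orthogonal to $\si_a$.

Fix $f\in\fH(W,\vp)$, and put $F_a:=\se_af$ and $N(a):=\int_W|f|^2e^{-\vp_a}d\sigma$. Then $\|F_a\|_a^2\le CN(a)$ and $\int N\,dV=\pi^n\|f\|_W^2$. The map $b\mapsto e^{z\cdot b}f$ is entire with values in $\fH(W,\vp_0)$, so $F_a(z)$ is an entire function of $(z,\bar a)$. We may therefore write $F_a(z)=F_0(z)+T(z)h(z,\bar a)$ with $h$ entire. Define
\[
\tilde F(z):=F_z(z)\quad\text{and}\quad\gamma:=\dbar\big(h(z,\bar z)\big).
\]
Then $\tilde F|_W=f$ and $\dbar\tilde F=T\gamma$. By \eqref{mean}, $|\tilde F|_\vp^2\le CN$.

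Fix $a$ and $\xi$, and let $p(z):=(z-a)\cdot\bar\xi$. For entire $H$ vanishing on $W$, put $\ell(H):=(H/T)(a)e^{-\psi(a)/2}$. Differentiating $F_a$ with respect to $\bar a$, we obtain
\begin{equation}\label{commutator}
e^{-\psi(a)/2}\sum\gamma_j(a)\bar\xi_j=\ell\big(\se_a(pf)-pF_a\big).
\end{equation}

\smallskip\noindent\emph{Step 2: the functional $\ell$.} By Lemma \ref{divide}, $\ell$ is bounded on $\si_a$. Let $G=Tg\in\si_a$ represent it. We claim that for some $\kappa>0$,
\begin{equation}\label{decay}
|g(z)|^2e^{-\psi_a(z)}\le Ce^{-2\kappa|z-a|}.
\end{equation}
The proof is the usual weighted argument for the decay of Bergman kernels; compare \cite{delin}. For $k\ge1$ let $w:=\exp\big(\kappa\langle z-a\rangle/(1+\langle z-a\rangle/k)\big)$, a bounded function. If $\kappa$ is small, independently of $k$, then $\ii\di\dbar(\psi_a+2\log w)\ge\omega$. By Theorem \ref{hor}(i), \eqref{mult} and Lemma \ref{divide}, there is a solution of $\dbar v=g\dbar(w^2)$ with
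\[
\|Tv/w\|_a^2\le C\kappa^2\int|g|^2w^2e^{-\psi_a}dV\le C\kappa^2\|wG\|_a^2.
\]
Then $H:=w^2G-Tv\in\si_a$, and Lemma \ref{divide} gives $|\ell(H)|\le C\|H/w\|_a\le C\|wG\|_a$. Therefore
\[
\|wG\|_a^2=\ell(H)+(Tv/w,wG)_a\le C\|wG\|_a+C\kappa\|wG\|_a^2.
\]
For small $\kappa$ this gives $\|wG\|_a\le C$. Letting $k\to\infty$ and applying Lemma \ref{divide} once more, we obtain \eqref{decay}.

The formula $\ell(H)=(H,G)_a$ remains valid for entire $H$ that vanish on $W$ and satisfy only $\|H/\langle z-a\rangle\|_a<+\infty$. To see this, let $\chi_R$ be our cut-off function at scale $R$, centered at $a$. By Lemma \ref{divide} and Theorem \ref{hor}(i) we can solve $\dbar v_R=(H/T)\dbar\chi_R$ with $\int|v_R|^2e^{-\psi_a}dV\to0$. Apply the formula to $\chi_RH-Tv_R\in\si_a$ and let $R\to\infty$, using \eqref{decay}. Since $\se_a(pf)\perp G$, it follows that the right side of \eqref{commutator} equals $-(F_a,\bar pG)_a$.

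\smallskip\noindent\emph{Step 3: the estimate for $\gamma$.} Let $\nabla G:=\di_\xi G-G\di_\xi\vp$. Since $\bar p=\di_\xi|z-a|^2$, we have $\nabla G-\bar pG=e^{\vp_a}\di_\xi(Ge^{-\vp_a})$. This function lies in $L^2(e^{-\vp_a})$, as one sees by letting $R\to\infty$ in the commutator identity
\[
\|e^{\vp_a}\di_\xi(\chi_RGe^{-\vp_a})\|_a^2=\|G\,\overline{\di_\xi\chi_R}\|_a^2+\int L\vp_a(\xi)|\chi_RG|^2e^{-\vp_a}dV.
\]
Integration by parts against $\chi_RF_a$ then shows that it is orthogonal to $F_a$. Hence $(F_a,\bar pG)_a=(F_a,\nabla G)_a$. As $F_a\perp\si_a$, we conclude that
\begin{equation}\label{gamma-dist}
\Big|\sum\gamma_j(a)\bar\xi_j\Big|^2e^{-\psi(a)}\le CN(a)\dist(\nabla G,\si_a)^2,
\end{equation}
the distance being taken in $L^2(e^{-\vp_a})$.

Now $\dbar\nabla G=-Tg\,\dbar\di_\xi\vp$. Also $|\dbar\di_\xi\vp|^2\le CL\vp(\xi)$, because the complex Hessian of $\vp$ is nonnegative and bounded. By Theorem \ref{hor}(i) and \eqref{decay} there is a smooth $v$ with $\dbar v=-g\,\dbar\di_\xi\vp$ and
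\[
\|Tv\|_a^2\le C\int e^{-2\kappa|z-a|}L\vp(\xi)\,dV.
\]
The function $H:=\nabla G-Tv$ belongs to $\sh(\C^n,\vp_a)$ and equals $g\,\di_\xi T$ on $W$. Moreover $|\di T|^2\le Ce^\lambda$ on $W$. Indeed, at points $a_j\in W$ the function $|\di T|^2e^{-\lambda}$ equals $|\di T_j(0)|^2e^{-\lambda_j(0)}$ in the notation of Lemma \ref{compact}, so it cannot tend to infinity. By \eqref{pl} and \eqref{decay},
\begin{align*}
\dist(H,\si_a)^2=\|\se_a(H|_W)\|_a^2&\le C\int_W|g|^2|\di_\xi T|^2e^{-\vp_a}d\sigma\\
&\le C\int e^{-2\kappa|z-a|}dm_\xi\le C\int e^{-2\kappa|z-a|}L\lambda(\xi)\,dV.
\end{align*}
In the last step we used $L\lambda(\xi)=m_\xi*\theta$. Combining these estimates with \eqref{compare} and \eqref{gamma-dist} gives
\begin{equation}\label{gamma}
\Big|\sum\gamma_j(a)\bar\xi_j\Big|^2e^{-\psi(a)}\le CN(a)\int e^{-2\kappa|z-a|}L\psi(\xi)\,dV(z).
\end{equation}

\smallskip\noindent\emph{Step 4: correction.} Let $\hat\psi:=\sum_{k\ge1}t_k\,\psi*\beta_k$, where $t_k:=(e^\kappa-1)e^{-\kappa k}$. Since $\sum t_k=1$ and $0\le\psi*\beta_k-\psi\le Ck^2$, the difference $\hat\psi-\psi$ is bounded. The form $\ii\di\dbar\hat\psi=(\ii\di\dbar\psi)*\sum t_k\beta_k$ is smooth, so $\hat\psi$ is smooth. Since $\sum t_k\beta_k(z)\ge ce^{-2\kappa|z|}$, inequality \eqref{gamma} implies
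\[
\Big|\sum\gamma_j\bar\xi_j\Big|^2\le CNe^{\hat\psi}L\hat\psi(\xi).
\]
By Theorem \ref{hor}(i) there is a smooth $v$ with $\dbar v=\gamma$ and $\int|v|^2e^{-\psi}dV\le C\|f\|_W^2$. By \eqref{mult}, $\tilde F-Tv$ is the required extension.\qed

\subsection{Proof of Theorem \ref{psh}(ii)}

It is known that a weight with a logarithmic pole along a third curve through a node obstructs extension; see the appendix of \cite{cp}. We use a smooth weight that approaches this situation along a sequence of nodes. Let
\[
W:=\{y\sin\pi x=0\}\quad\text{and}\quad\vp:=|x|^2+|y|^2+\log\big(|y-\sin\pi x|^2+|e^{-x}|^2\big).
\]
The curve $W$ consists of the lines $x\in\Z$ and one line orthogonal to them, so it is uniformly flat in the sense of \cite{pv}. Since $\sigma(B(z,r))=O(r^3)$ uniformly in $z$ and $\ii\di\dbar\vp\ge\omega$, we have $D^+_\vp(W)=0$.

For integers $k\ge2$ let $f_k$ be the restriction to $W$ of $e^{kx-k^2/2}\sin\pi x$. Then $\|f_k\|_W^2\le\int_\C e^{-|x-k|^2}dV=\pi$. Any entire extension of $f_k$ has the form $F=e^{kx-k^2/2}Q$, where $Q=(1+yh)\sin\pi x$ with $h$ entire. In the volume-preserving coordinates $t=x-k$, $w=y-\sin\pi x$, we have $|\di_tQ(0,0)|=\pi$. On the bidisk $|t|,|w|<1$ the function $y$ is bounded independently of $k$. By the sub-mean value property in $w$ and the Cauchy estimate in $t$,
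\[
\|F\|^2\ge c\int_{|t|,|w|<1}\frac{|Q|^2\,dV}{|w|^2+e^{2-2k}}\ge c\pi\log(1+e^{2k-2})\int_{|t|<1}|Q(t,0)|^2dV\ge c'(k-1).
\]
By Lemma \ref{open}, $\sr_W$ is not surjective.\qed

\section{Algebraic hypersurfaces}

It costs nothing to treat exponential polynomials, i.e., entire functions whose translates span a finite-dimensional space.

\begin{prop}\label{exp}
Let $\vp$ satisfy \eqref{bf}, and suppose the ideal of $W$ is generated by an exponential polynomial $T$. Then $\sr_W$ is surjective if and only if every nonzero limit of functions $c_jT(\cdot+a_j)$ has a reduced divisor.
\end{prop}

\begin{proof}
Let $T_a$ be the positive multiple of $T(\cdot+a)$ whose maximum modulus on the closed unit ball is $1$. These functions lie in the unit sphere of a finite-dimensional space of functions of exponential type. Hence $|T_a(z)|\le Ce^{C|z|}$ uniformly in $a$, and Jensen's formula gives $\sigma(B(a,r))\le Cr^{2n-1}$ for $r\ge1$. Thus $D_\vp^+(W)=0$. By compactness of the sphere, the limits of $W$ are exactly the divisors in the statement. Now apply Theorem \ref{main}.
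\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
The first assertion is a case of Proposition \ref{exp}.

Let $n=2$. After a linear change of coordinates, which does not affect whether limits are reduced or smooth, $P$ is monic of degree $\deg P$ in $y$. For large $|x|$ its roots $y_k(x)$ are distinct, locally holomorphic and $O(|x|)$. By the Cauchy estimates their derivatives are bounded. Consider a limit of $W$ along $a_j=(x_j,b_j)$. If $x_j$ is bounded, the limit is empty or a translate of $W$. If $x_j\to\infty$, then along a subsequence each function $y_k(x_j+\cdot)-b_j$ converges locally uniformly or tends to infinity, and the limit of $W$ is the sum of the graphs of the finite limits. If
\begin{equation}\label{sep}
\liminf_{x\to\infty}\ \min_{k\ne l}|y_k(x)-y_l(x)|>0,
\end{equation}
these graphs are disjoint. If \eqref{sep} fails, choose $x_j\to\infty$ with $y_k(x_j)-y_l(x_j)\to0$, and let $b_j=y_k(x_j)$. By Hurwitz's Theorem, two of the graphs then coincide. So $\sr_W$ is surjective if and only if \eqref{sep} holds. In that case, if $W$ is smooth then so are all its limits. Proposition \ref{flat} now gives the assertion for $n=2$.

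For $n\ge3$ let $P=z_1z_2z_3-1$, whose zero set $W$ is smooth and connected. Every nonzero limit of polynomials $c_jP(\cdot+a_j)$ has degree at most $1$ in each variable, and is therefore square-free. Thus $\sr_W$ is surjective. But $j^{-1}P(z_1,z_2,z_3+j)\to z_1z_2$, whose zero set is singular. By Proposition \ref{flat}, $W$ is not uniformly flat.
\end{proof}

\begin{rmk}
The polynomials $xy^2-1$ and $xy^2-z$ both have the limit $y^2$. Hence extension from their zero sets fails for every weight satisfying \eqref{bf}. For the Gaussian weight this was proved in \cite{mpv}.

The same obstruction affects the curve $xy\sin y=1$, since $j^{-1}((x+j)y\sin y-1)\to y\sin y$, which has a double zero. By Proposition \ref{exp}, extension from this curve fails, contrary to Theorem 2 of \cite{pv} as stated in the arXiv version. The proof there overlooks the end $x\to\infty$, $y\to0$, along which the curve resembles $xy^2=1$.

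The example is repaired by taking $xg(y)=1$ with $g(y)=(y-1)\sin y$. Along subsequences, the functions $g(y+b)/((1+|b|)e^{|\operatorname{Im}b|})$ converge to nonzero multiples $g_\infty$ of translates of $g$, $\sin y$ or $e^{\pm\ii y}$, all of which have only simple zeros. The limits of the curve are therefore the divisors of functions of the form $g_\infty(y)$ or $(x+a)g_\infty(y)-c$, and these are reduced. One of them is the singular curve $x\sin y=0$. Thus $\{xg(y)=1\}$ is smooth, is not uniformly flat, and has the extension property.
\red
\end{rmk}

\begin{thebibliography}{GHOR-2019}

\bibitem[BO-1995]{bo} Berndtsson, B.; Ortega-Cerd\`a, J., {\it On interpolation and sampling in Hilbert spaces of analytic functions.} J. Reine Angew. Math. 464 (1995), 109--128.

\bibitem[CP-2020]{cp} Cao, J.; P\u aun, M., {\it On the Ohsawa-Takegoshi extension theorem} (with an appendix by B. Berndtsson). arXiv:2002.04968.

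\bibitem[Del-1998]{delin} Delin, H., {\it Pointwise estimates for the weighted Bergman projection kernel in $\C^n$, using a weighted $L^2$ estimate for the $\dbar$ equation.} Ann. Inst. Fourier 48 (1998), 967--997.

\bibitem[Dem-2012]{d} Demailly, J.-P., {\it Complex Analytic and Differential Geometry.} Online book, 2012.

\bibitem[F-1959]{f} Federer, H., {\it Curvature measures.} Trans. Amer. Math. Soc. 93 (1959), 418--491.

\bibitem[GHOR-2019]{ghor} Gr\"ochenig, K.; Haimi, A.; Ortega-Cerd\`a, J.; Romero, J. L., {\it Strict density inequalities for sampling and interpolation in weighted spaces of holomorphic functions.} J. Funct. Anal. 277 (2019); arXiv:1808.02703.

\bibitem[H-1990]{h} H\"ormander, L., {\it An Introduction to Complex Analysis in Several Variables.} Third edition, North-Holland, 1990.

\bibitem[MPV-2023]{mpv} Mandal, A.; Pingali, V. P.; Varolin, D., {\it Erratum to ``Non-uniformly flat affine algebraic hypersurfaces''.} Nagoya Math. J. (2023).

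\bibitem[OSV-2006]{osv} Ortega-Cerd\`a, J.; Schuster, A.; Varolin, D., {\it Interpolation and sampling hypersurfaces for the Bargmann-Fock space in higher dimensions.} Math. Ann. 335 (2006), 79--107.

\bibitem[OS-1998]{os} Ortega-Cerd\`a, J.; Seip, K., {\it Beurling-type density theorems for weighted $L^p$ spaces of entire functions.} J. Anal. Math. 75 (1998), 247--266.

\bibitem[Pe-1971]{per} Perelomov, A. M., {\it On the completeness of a system of coherent states.} Theoret. and Math. Phys. 6 (1971), 156--164.

\bibitem[Pi-2014]{p} Pingali, V. P., {\it Weighted interpolation from certain singular affine hypersurfaces.} arXiv:1408.6144.

\bibitem[PV-2016]{pv} Pingali, V. P.; Varolin, D., {\it Bargmann-Fock extension from singular hypersurfaces.} J. Reine Angew. Math. 717 (2016), 227--249. Numbering refers to arXiv:1403.0817.

\bibitem[PV-2021]{pv2} Pingali, V. P.; Varolin, D., {\it Nonuniformly flat affine algebraic hypersurfaces.} Nagoya Math. J. (2021); arXiv:1810.00895.

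\bibitem[S-1992]{seip} Seip, K., {\it Density theorems for sampling and interpolation in the Bargmann-Fock space. I.} J. Reine Angew. Math. 429 (1992), 91--106.

\bibitem[SW-1992]{sw} Seip, K.; Wallst\'en, R., {\it Density theorems for sampling and interpolation in the Bargmann-Fock space. II.} J. Reine Angew. Math. 429 (1992), 107--113.

\bibitem[WZ-2026]{wz} Wang, X.; Zhang, L., {\it On the uniform flatness of polynomial graphs.} arXiv:2609.15599.

\end{thebibliography}
\end{document}
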